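\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand\bC{{\mathbb C}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bD{{\mathbb D}}
\newcommand\fj{{\mathfrak j}}
\newcommand\fm{{\mathfrak m}}
\newcommand\CA{{\mathcal A}}
\newcommand\CE{{\mathcal E}}
\newcommand\CF{{\mathcal F}}
\newcommand\CG{{\mathcal G}}
\newcommand\CH{{\mathcal H}}
\newcommand\CL{{\mathcal L}}
\newcommand\CO{{\mathcal O}}
\newcommand\Inn{\mathsf{Inn}}
\newcommand\IC{\mathsf{IC}}
\newcommand\sgn{\mathsf{sgn}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
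\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Extensions between Arthur packets]{Extensions between Arthur packets: degeneration from the open orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide when there is a nonzero Ext-group between two Arthur packets, for the unipotent representations of all split semisimple $p$-adic groups and for all representations of symplectic and odd orthogonal groups. This happens exactly when the two parameters agree on the diagonal $SL(2)$. The total dimension of the Ext-groups is then at least that of the cohomology of the centraliser of the common restriction. This extends to these groups, in a quantitative form, a conjecture made by Chan and Prasad for general linear groups.
\end{abstract}

\maketitle

\section{Introduction}

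Throughout, $F$ is a nonarchimedean local field, $W_F$ is its Weil group, and $\CG$ is a split connected semisimple $F$-group with complex dual group $G$. We consider smooth complex representations of $\CG'(F)$, where $\CG'$ runs over the set $\Inn\CG$ of pure inner twists. Let
\[
\psi:W_F\times SL(2,\bC)\times SL(2,\bC)\to G
\]
be an \emph{Arthur parameter}. Its \emph{diagonal restriction} $\psi^\Delta(w,g)=\psi(w,g,g)$ is a tempered Langlands parameter. Two Arthur parameters have the same infinitesimal character precisely when their diagonal restrictions are conjugate.

The microlocal construction of \cite{ABV,Vo,CFMMX} assigns to each irreducible representation $\pi$ a multiplicity $m_\psi(\pi)\in\bZ_{\ge0}$, whose definition is recalled in section \ref{s:setup}. The \emph{Arthur packet} $\CA(\psi)$ is the set of $\pi$ with $m_\psi(\pi)>0$. We work in either of two settings:
\begin{enumerate}
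\item[(U)] $\CG$ is arbitrary and the parameters are trivial on inertia, so that the packets consist of unipotent representations;
\item[(C)] $F$ has characteristic zero, $\CG$ is $Sp(2k)$ or $SO(2k+1)$, and the parameters are arbitrary.
\end{enumerate}
In case (C), the recent preprint \cite[Theorem 18.5]{CH+} identifies $\CA(\psi)$ with the endoscopic packet of \cite{Ar}. Our proofs do not use this identification.

For representations $X,Y$ of finite length of the same group $\CG'(F)$, put
\[
\ext(X,Y)=\sum_{i\ge 0}\dim\Ext^i_{\CG'(F)}(X,Y),
\]
and put $\ext(X,Y)=0$ if the groups are different. This number is finite \cite{SS}. For irreducible $X$ and $Y$, it vanishes unless their supercuspidal supports agree. For general linear groups, whose Arthur packets are singletons, the following converse was proposed; see \cite[Conjecture 5.1]{Qa} and \cite[Conjecture 1.1]{CZ}.

\begin{conjecture}[Chan--Prasad]\label{c:CP}
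If $\pi$ and $\pi'$ are representations of Arthur type of a general linear group with the same supercuspidal support, then $\ext(\pi,\pi')\ne0$.
\end{conjecture}

Chan and Zhou \cite{CZ} proved this when one of the two is a Speh representation. They also report an unpublished proof of the whole conjecture, shown to them by Q.~Chen. For other groups the statement is false as it stands.

\begin{example}
The tempered packet of $G_2$ attached to the subregular nilpotent orbit contains two discrete series with Iwahori-fixed vectors. They have the same supercuspidal support, but all Ext-groups between them vanish, by \cite{Me}.
\end{example}

The problem therefore has to be posed for packets.

\medskip

\noindent{\it Extensions between Arthur packets}: For which pairs $(\psi,\psi')$ are there $\pi\in\CA(\psi)$ and $\pi'\in\CA(\psi')$ with $\ext(\pi,\pi')\neq0$?

\medskip

Outside type $A$, Ext-groups have been computed between generalised Steinberg representations \cite{Ca,Da,Or}, between tempered representations \cite{Me,OS}, and recently between Hecke algebra modules with a single Weyl group type \cite{Ch}. The duality theorem of \cite{SS} converts these results into results about Aubert duals. We know of no earlier result there that covers general parameters which are nontrivial on both copies of $SL(2,\bC)$.

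For a tempered parameter $\varphi$, let $A_\varphi$ be the component group of $Z_G(\varphi)$, and write $\tau_\rho$, $\rho\in\Irr A_\varphi$, for the members of its L-packet. If $\omega$ is a supercuspidal support for one of the groups $\CG'(F)$, set
\[
\Pi_\psi^\omega=\bigoplus_{\pi\text{ with support }\omega}\pi^{\oplus m_\psi(\pi)}.
\]
We prove:

\begin{theorem}\label{t:main}
Let $\psi,\psi'$ be Arthur parameters in setting \textup{(U)} or \textup{(C)}.
\begin{enumerate}
\item There exist representations $\pi\in\CA(\psi)$ and $\pi'\in\CA(\psi')$ with $\ext(\pi,\pi')\ne0$ if and only if $\psi^\Delta$ and $\psi'^\Delta$ are conjugate. In that case $\pi$ and $\pi'$ can be taken to be representations of the split group $\CG(F)$.
\item Suppose $\psi^\Delta=\psi'^\Delta=\varphi$, and let $r$ be the rank of $Z_G(\varphi)^0$. For every supercuspidal support $\omega$,
\begin{equation}\label{e:main}
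\ext(\Pi_\psi^\omega,\Pi_{\psi'}^\omega)\ \ge\ 2^r\sum_{\rho}(\dim\rho)^2,
\end{equation}
where the sum is over those $\rho\in\Irr A_\varphi$ for which $\tau_\rho$ has support $\omega$.
\end{enumerate}
\end{theorem}

Summed over $\omega$, the right hand side of \eqref{e:main} is $2^r|A_\varphi|=\dim H^*(Z_G(\varphi),\bC)$. Equality holds, for instance, when $\varphi$ is discrete and $\psi=\psi'$ is tempered \cite{Me}. In type $A$, only the lower bound is claimed as new.

The theorem is a combination of Theorems \ref{t:one} and \ref{t:ext}. The second of these bounds $\ext(\pi,\pi')$ from below for arbitrary irreducible representations with the infinitesimal character of $\varphi$. When $A_\varphi$ is abelian, as it always is in case (C), we obtain a canonical map from the L-packet of $\varphi$ to $\CA(\psi)$ which picks out the required representations (Corollary \ref{c:map}).

\medskip

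The starting point is Ciubotaru's paper \cite{Ci} on parabolic subgroups with abelian unipotent radical. There, Arthur parameters are treated as decompositions of a Lie triple for the open orbit of a prehomogeneous space into two commuting triples. Ginzburg's theorem \cite{Gi} is then used to see that a cuspidal local system on the open orbit contributes to all of the resulting packets. In section \ref{s:open}, we put these two ingredients together in general. Rescaling one of the commuting triples gives a curve which degenerates from the open orbit to the conormal bundle of the Arthur orbit. It follows that the direct image of every equivariant local system on the open orbit contributes to every Arthur packet. In section \ref{s:ext}, we show that two composition factors of such a direct image always give representations with a nonzero Ext-group. The proof deforms the sheaf attached to the diagonal of the parameter space. Section \ref{s:explicit} contains examples.

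\section{Setup}\label{s:setup}

Fix a tempered parameter $\varphi$. The group $J=Z_G(\varphi(W_F))$ is reductive, possibly disconnected. Let $\{e,h,f\}$ be the Lie triple in its Lie algebra $\fj$ given by $\varphi|_{SL(2,\bC)}$, and let $\fj(i)$ be the $i$-eigenspace of $\ad h$. Put
\[
M=Z_J(h),\qquad \fm=\fj(0),\qquad V=\fj(2),\qquad n=\dim V.
\]
The Killing form $\kappa$ of $\fj$ is nondegenerate on $[\fj,\fj]$ and identifies $V^*$ with $\fj(-2)$. There are finitely many $M$-orbits in $V$, and they correspond to the Langlands parameters with the infinitesimal character of $\varphi$ \cite{Vo,CFMMX}. For $x\in V$, let $M_x$ be the stabiliser and $A_x$ its component group. The orbit $U=M\cdot e$ is open. The stabiliser $Z=M_e$ equals $Z_G(\varphi)$, so $A_e=A_\varphi$.

An Arthur parameter with $\psi^\Delta=\varphi$ gives two commuting Lie triples $\{e_1,h_1,f_1\}$ and $\{e_2,h_2,f_2\}$ in $\fj$, either of which may be zero, such that
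\begin{equation}\label{e:pair}
h_1+h_2=h,\qquad e_1,e_2\in V,\qquad f_1,f_2\in V^*.
\end{equation}
In the language of \cite{Ci}, the orbits of $e_1$ and $e_2$ form an \emph{Arthur pair}. Set $\CO_\psi=M\cdot e_1$.

We use equivariant constructible derived categories with complex coefficients \cite{BL}. All functors are derived, and $\Hom_M^*(\CF,\CF')=\bigoplus_i\Hom_{D^b_M}(\CF,\CF'[i])$. Let $\Sigma$ be the set of simple $M$-equivariant perverse sheaves on $V$. Its elements are the sheaves $\IC(x,\rho)$ extending the local systems $\CL_\rho$ on $M\cdot x$, for $\rho\in\Irr A_x$. Since the groups $A_x$ are finite, Verdier duality and complex conjugation of the coefficients have the same effect on $\Sigma$:
\begin{equation}\label{e:conj}
\bD S\cong\overline S,\qquad S\in\Sigma.
\end{equation}
For an equivariant perverse sheaf $P$, let $m_\psi(P)$ be the multiplicity, in the characteristic cycle $CC(P)$, of the closure of the conormal bundle of a connected component of $\CO_\psi$. It does not depend on the component, and it is additive in exact sequences.

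The local Langlands correspondence gives a bijection $S\mapsto\pi(S)$ from $\Sigma$ to the set of irreducible representations of the groups $\CG'(F)$ with the infinitesimal character of $\varphi$. See \cite{Lu1,So1} in case (U), and \cite{Ar} and \cite[Theorems C and D]{AMS3} in case (C). We have $\tau_\rho=\pi(\IC(e,\rho))$, and for the trivial character $\rho=1$ this is a representation of $\CG(F)$. By definition $m_\psi(\pi(S))=m_\psi(S)$, and $m_\psi$ vanishes at all other infinitesimal characters.

The supercuspidal support of a representation determines its infinitesimal character. Let $\Sigma=\bigsqcup_\omega\Sigma_\omega$ be the partition according to the supercuspidal support of $\pi(S)$. Put
\[
L_\omega=\bigoplus_{S\in\Sigma_\omega}S,\qquad B_\omega=\Hom^*_M(L_\omega,L_\omega).
\]
The algebra $B_\omega$ is nonnegatively graded and finite over its central subalgebra coming from $H^*_M(\mathrm{pt})$. Its degree zero part is spanned by the orthogonal idempotents $1_S$. Let $\bC_S$ be the one-dimensional graded module attached to $1_S$. Finally, for $x\in V$, choose a maximal torus $T_x$ of $M_x$, and let $A_x^T$ be the image of $Z_{M_x}(T_x)$ in $A_x$.

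We need the following properties of the correspondence.

\begin{theorem}[Lusztig, Aubert--Moussaoui--Solleveld, Solleveld]\label{t:input}
In settings \textup{(U)} and \textup{(C)}:
\begin{enumerate}
\item The category of representations of finite length whose composition factors have support $\omega$ is equivalent to the category of finite-dimensional $B_\omega$-modules on which $B_\omega^{>0}$ acts nilpotently. The equivalence takes $\pi(S)$ to $\bC_S$.
\item If $S\in\Sigma_\omega$ and $\CL_\rho$ occurs in a cohomology sheaf of $S|_{M\cdot x}$, then $\IC(x,\rho)\in\Sigma_\omega$.
\item If $\rho,\rho'\in\Irr A_x$ have a common constituent on $A_x^T$, then $\IC(x,\rho)$ and $\IC(x,\rho')$ lie in the same set $\Sigma_\omega$.
\end{enumerate}
\end{theorem}

Claim (1) is \cite[Theorems A and E]{So2}, which builds on \cite{Lu2}. Theorem A there is phrased with $M\times\bC^\times$-equivariance, where $t\in\bC^\times$ acts by $t^{-2}$, and with a completion at a point $(ch,c)$. To obtain the form above, write $M\times\bC^\times=M\times\{(t^h,t)\}$. The second factor acts trivially on $V$, so it contributes only a polynomial variable, which is specialised to $c$. The component of $(ch,c)$ in $\fm$ is zero. Replacing the semisimple complex of \cite{So2} by $L_\omega$ is a Morita equivalence.

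Claim (2) says that the local systems occurring in that semisimple complex all have the given cuspidal support; see \cite[Proposition 3.7 and \S4]{AMS2}. Claim (3) is the compatibility of cuspidal supports with Levi subgroups \cite[Proposition 5.6]{AMS1}. On the $p$-adic side, it says that both representations are subquotients of the representation induced from one essentially square-integrable representation of the Levi subgroup dual to $Z_G(T_x)$.

Both $B_\omega$ and the algebra describing a Bernstein component are finite over a Noetherian centre. By the Artin--Rees lemma, the Yoneda Ext-groups of the two categories in (1) agree with those of the full module categories. Hence
\begin{equation}\label{e:ext}
\Ext^i_{\CG'(F)}(\pi(S),\pi(S'))\cong\Ext^i_{B_\omega}(\bC_S,\bC_{S'}),\qquad S,S'\in\Sigma_\omega.
\end{equation}
We use left modules. The other convention exchanges $S$ and $S'$, and all our bounds are symmetric in these two.

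\begin{lemma}\label{l:blocks}
\
\begin{enumerate}
\item The group $A_x^T$ acts trivially on $H^*_{M_x^0}(\mathrm{pt})$ and on $H^*(M_x^0)$.
\item If $S\in\Sigma_\omega$ and $S'\in\Sigma_{\omega'}$ with $\omega\ne\omega'$, then $\Hom^*_M(S,S')=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $H^*_{M_x^0}(\mathrm{pt})$ embeds in $H^*_{T_x}(\mathrm{pt})$, on which the centraliser of $T_x$ acts trivially. By transgression, $H^*(M_x^0)$ is naturally the exterior algebra on the space of indecomposables of that ring. This proves (1).

For (2), filter $V$ by orbits. It suffices to show that $\Hom^*_M(\iota^*S,\iota^!S')=0$ for the inclusion $\iota$ of each orbit $M\cdot x$. Since $\iota^!S'=\bD\iota^*\bD S'$, formula \eqref{e:conj} shows that the same irreducible local systems occur in $\iota^!S'$ and in $\iota^*S'$. By Theorem \ref{t:input}(2), we are reduced to the vanishing of
\[
\Hom^*_M(\CL_\rho,\CL_{\rho'})=\Hom_{A_x}\big(\rho,\rho'\otimes H^*_{M_x^0}(\mathrm{pt})\big)
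\]
when $\IC(x,\rho)\in\Sigma_\omega$ and $\IC(x,\rho')\in\Sigma_{\omega'}$. This follows from (1) and Theorem \ref{t:input}(3).
\end{proof}

\section{Arthur pairs and the open orbit}\label{s:open}

Choose bases of the spaces $\fj(i)$. Define a character of $M$ and a polynomial on $V$ by
\[
\chi(m)=\prod_{i\in\bZ}\det(m\mid\fj(i))^i,\qquad
\delta(x)=\prod_{i>0}\det\big((\ad x)^i:\fj(-i)\to\fj(i)\big)^i.
\]
Then $\delta(m\cdot x)=\chi(m)\delta(x)$ and $d\chi=\kappa(h,\,\cdot\,)$. The determinants in $\delta$ are classical relative invariants. The exponents are chosen so that the next lemma holds.

\begin{lemma}\label{l:invariant}
\
\begin{enumerate}
\item $U=\{x\in V\mid\delta(x)\ne0\}$.
\item If $\{x,h,y\}$ is a Lie triple, then $x\in U$ and $d\log\delta(x)=y$.
\item If $x\notin U$, then $\chi$ is nontrivial on $M_x^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\{x,h,y\}$ is a Lie triple, then $\delta(x)\neq0$ by $\mathfrak{sl}(2)$-theory. In particular $\delta$ does not vanish on $U$. Conversely, $\delta(x)\ne0$ implies $(\ad x)^2\fj(-2)=V$. Hence $[\fm,x]=V$ and $x\in U$. This proves (1). For (2), it remains to observe that for $a\in\fm$,
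\[
\kappa(y,[a,x])=\kappa([x,y],a)=d\chi(a)=\langle d\log\delta(x),[a,x]\rangle.
\]

For (3), choose a Lie triple $\{x,h_x,y\}$ with $h_x\in\fm$ and $y\in\fj(-2)$, taking the zero triple if $x=0$. The element $z=h-h_x$ commutes with this triple. So $z$ lies in the Lie algebra of $M_x$, and $\kappa(h_x,z)=\kappa([x,y],z)=0$. Therefore $d\chi(z)=\kappa(z,z)$. By (2), $z\ne0$. Moreover $z\in[\fj,\fj]$, and $\ad z$ is semisimple with integer eigenvalues because $h$ and $h_x$ commute. Thus $\kappa(z,z)>0$.
\end{proof}

By (1), the open embedding $j:U\to V$ is affine. Hence
\[
P_\rho=j_*\CL_\rho[n],\qquad\rho\in\Irr A_\varphi,
\]
is perverse. For $S\in\Sigma$, let $d_\rho(S)=[P_\rho:S]$ be its Jordan--H\"older multiplicity. By the Kazhdan--Lusztig formula \cite[Theorem E]{So2}, $d_\rho(S)$ is, up to sign, the coefficient of $\tau_\rho$ in the expansion of $\pi(S)$ in standard modules. We will not use this interpretation.

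The socle of $P_\rho$ is $\IC(e,\rho)$, so $P_\rho$ is indecomposable. Lemma \ref{l:blocks}(2) then gives
\begin{equation}\label{e:support}
d_\rho(S)\ne0\quad\Longrightarrow\quad\pi(S)\text{ and }\tau_\rho\text{ have the same supercuspidal support.}
\end{equation}

\begin{theorem}\label{t:one}
Suppose $\psi^\Delta=\varphi$. For every $\rho\in\Irr A_\varphi$,
\[
\sum_{S\in\Sigma}d_\rho(S)\,m_\psi(S)=\dim\rho.
\]
\end{theorem}

\begin{proof}
The left hand side is $m_\psi(P_\rho)$. Let $\Gamma$ be the closure in $V\times V^*\times\bC$ of
\[
\{(x,\ s\,d\log\delta(x),\ s)\mid x\in U,\ s\in\bC^\times\},
\]
and let $\Gamma_0\subset V\times V^*=T^*V$ be its scheme-theoretic fibre over $s=0$. Since $\Gamma$ is an irreducible variety of dimension $n+1$, the scheme $\Gamma_0$ has pure dimension $n$. Ginzburg's theorem \cite[Theorem 3.2]{Gi}, applied to a local system on the complement of $\{\delta=0\}$, states that
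\[
CC(P_\rho)=(\dim\rho)\,[\Gamma_0].
\]
Let $\Lambda$ be the closure of the conormal bundle of the component of $\CO_\psi$ through $e_1$. We must show that $\Lambda$ has multiplicity one in $[\Gamma_0]$. We work at the point $p=(e_1,f_2)$, with the notation of \eqref{e:pair}.

Firstly, $p\in\Gamma_0$. Indeed, the two triples commute, so for each $t\ne0$,
\[
\{e_1+te_2,\ h,\ f_1+t^{-1}f_2\}
\]
is a Lie triple. By Lemma \ref{l:invariant}(2), the point $(e_1+te_2,\ tf_1+f_2,\ t)$ lies in $\Gamma$. Now let $t$ tend to $0$.

Next, let $Y\subset V\times V^*$ be the subscheme defined by $[x,y]=0$. By Lemma \ref{l:invariant}(2), the equation $[x,y]=sh$ holds on $\Gamma$. So $\Gamma_0$ is a closed subscheme of $Y$. The Zariski tangent space $T_pY$ is the kernel of
\begin{equation}\label{e:tangent}
\fj(2)\oplus\fj(-2)\to\fj(0),\qquad(u,v)\mapsto[u,f_2]+[e_1,v].
\end{equation}
Decompose $\fj$ under $\mathfrak{sl}(2)\times\mathfrak{sl}(2)$. Consider an irreducible summand with highest weight $(a,b)$ and weight basis $w_{i,i'}$. Its intersection with $\fj(0)$ is spanned by the vectors $w_{i,-i}$. The image of $\ad e_1$ in this intersection is spanned by those with $i\ne-a$, and the image of $\ad f_2$ by those with $-i\neq b$. So the summand contributes a line to the cokernel of \eqref{e:tangent} if $a=b$, and nothing otherwise. The number of summands with $a=b$ is the dimension of the space of invariants of the diagonal $\mathfrak{sl}(2)$, which is $\dim\fj(0)-n$. Hence \eqref{e:tangent} has rank $n$, and $\dim T_pY=n$.

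The local ring of $Y$ at $p$ thus has embedding dimension $n$, and it has the $n$-dimensional local ring of $\Gamma_0$ as a quotient. It follows that the two rings are equal and regular. Finally, a pair $(x,y)$ is conormal to the orbit of $x$ exactly when $[x,y]=0$. So $\Lambda$ is an $n$-dimensional subvariety of $Y$ through $p$. Therefore $\Gamma_0=Y=\Lambda$ as schemes near $p$.
\end{proof}

It is known that the orbit of $p$ is dense in the conormal bundle of $\CO_\psi$ \cite[\S6.6]{CFMMX}. Together with $p\in\Gamma_0$, this says that $\Lambda$ is a \emph{good Lagrangian} in the sense of Sato, Kashiwara, Kimura and Oshima. The last step of the proof follows their treatment of such Lagrangians \cite{SKKO}.

\begin{corollary}\label{c:cusp}
Suppose $\psi^\Delta=\varphi$. Every supercuspidal support which occurs in the L-packet of $\varphi$ occurs in $\CA(\psi)$. If $\tau_\rho$ is supercuspidal, then $m_\psi(\tau_\rho)=\dim\rho$.
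\end{corollary}

\begin{proof}
Combine Theorem \ref{t:one} with \eqref{e:support}. If $\tau_\rho$ is supercuspidal, it is the only irreducible representation with its support, and so $P_\rho=\IC(e,\rho)$.
\end{proof}

For classical groups, the packets containing a given supercuspidal representation are known from the work of M\oe glin; see \cite[\S8]{HLL}. For adjoint exceptional groups, the unipotent packets with real infinitesimal character are tabulated in \cite{CO}.

\section{Extensions}\label{s:ext}

The group $A_\varphi$ acts on $H^*(Z^0)$ by conjugation. For $\rho,\rho'\in\Irr A_\varphi$, set
\[
b(\rho,\rho')=\dim\Hom_{A_\varphi}(\rho,\rho'\otimes H^*(Z^0)).
\]
This is symmetric in $\rho$ and $\rho'$, because $H^*(Z^0)$ is defined over $\mathbb Q$. Also $b(\rho,\rho)\ge1$.

\begin{theorem}\label{t:ext}
For all $S,S'\in\Sigma$,
\[
\ext(\pi(S),\pi(S'))\ \ge\sum_{\rho,\rho'\in\Irr A_\varphi}d_\rho(S)\,b(\rho,\rho')\,d_{\rho'}(S').
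\]
\end{theorem}

The shape of this bound is that of Brauer reciprocity, with the $d_\rho(S)$ as decomposition numbers. We prove it by comparing both sides with a third quantity. For an equivariant complex $\CF$ and a simple equivariant perverse sheaf $P$, put
\[
\ell_P(\CF)=\sum_i[{}^pH^i\CF:P].
\]
In a distinguished triangle, the value of $\ell_P$ on any term is at most the sum of its values on the other two. Let $M\times M$ act on $M\times V$ by $(g,g')\cdot(m,x)=(gmg'^{-1},g'\cdot x)$, and define
\[
\mu:M\times V\to V\times V,\quad\mu(m,x)=(m\cdot x,x),\qquad K=\mu_*\bC_{M\times V}\in D^b_{M\times M}(V\times V).
\]
On quotient stacks, $\mu$ is the diagonal of $[V/M]$. The simple $M\times M$-equivariant perverse sheaves on $V\times V$ are the $S\boxtimes\bD S'$. Theorem \ref{t:ext} follows at once from the next two propositions.

\begin{proposition}\label{p:upper}
$\ell_{S\boxtimes\bD S'}(K)\le\ext(\pi(S),\pi(S'))$.
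\end{proposition}

\begin{proof}
Put $L=\bigoplus_{S\in\Sigma}S$ and $B=\Hom^*_M(L,L)$. By Lemma \ref{l:blocks}(2), $B=\prod_\omega B_\omega$. Consider the functor
\[
\mathsf H(\CF)=\Hom^*_{M\times M}(L\boxtimes\bD L,\CF).
\]
By the K\"unneth formula, the graded endomorphism algebra of $L\boxtimes\bD L$ is $B\otimes B^{\mathrm{op}}$, with the usual sign rule. So $\mathsf H$ takes values in graded $B$-bimodules, and $\mathsf H(S\boxtimes\bD S')$ is the indecomposable projective bimodule $B1_{S'}\otimes1_SB$.

Restriction to $\{1\}\times V$ is an equivalence $D^b_{M\times M}(M\times V)\cong D^b_M(V)$. By adjunction, for $\CF_1,\CF_2\in D^b_M(V)$ we obtain natural isomorphisms
\[
\Hom^*_{M\times M}(\CF_1\boxtimes\bD\CF_2,K)\cong\Hom_M^*(\CF_1\otimes\bD\CF_2,\bC_V)\cong\Hom^*_M(\CF_1,\CF_2[-2n]).
\]
Thus $\mathsf H(K)$ is the regular bimodule $B$, up to a shift.

Let $Q_\bullet\to B$ be a minimal graded projective resolution of this bimodule. We count its terms as in \cite{Ha}. The resolution splits as a complex of right modules, so $Q_\bullet\otimes_B\bC_S$ is a projective resolution of $\bC_S$. By minimality, the differential of $\bC_{S'}\otimes_BQ_\bullet\otimes_B\bC_S$ is zero. Hence the number of summands of $Q_i$ which are shifts of $B1_{S'}\otimes1_SB$ equals
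\[
\dim\Tor_i^B(\bC_{S'},\bC_S)=\dim\Ext^i_B(\bC_S,\bC_{S'}).
\]
By \eqref{e:ext}, these numbers add up to $\ext(\pi(S),\pi(S'))$. In particular, $Q_\bullet$ has finite length and finitely generated terms.

We now lift the resolution to complexes of sheaves. Put $K_0=K$. Suppose that $K_i$ has been constructed and that $\mathsf H(K_i)$ has the resolution $Q_{\bullet\ge i}$. Write $Q_i=\mathsf H(X_i)$, where $X_i$ is a finite sum of shifted simple perverse sheaves. By Yoneda's lemma, the surjection $Q_i\to\mathsf H(K_i)$ comes from a morphism $X_i\to K_i$. Complete it to a distinguished triangle
\[
K_{i+1}\to X_i\to K_i\to .
\]
The long exact sequence identifies $\mathsf H(K_{i+1})$ with the kernel of that surjection, so the construction continues. For large $i$ we have $\mathsf H(K_i)=0$. Then $K_i=0$, because the simple perverse sheaves generate the derived category. Therefore
\[
\ell_{S\boxtimes\bD S'}(K)\le\sum_i\ell_{S\boxtimes\bD S'}(X_i)=\ext(\pi(S),\pi(S')).\qedhere
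\]
\end{proof}

The complex $K$ is built from one piece for each orbit, and the perverse cohomologies of these pieces may cancel. To isolate the open orbit we twist by unipotent local systems of growing rank, a device borrowed from Beilinson \cite{Be}.

\begin{proposition}\label{p:lower}
$\displaystyle\ell_{S\boxtimes\bD S'}(K)\ge\sum_{\rho,\rho'}d_\rho(S)\,b(\rho,\rho')\,d_{\rho'}(S')$.
\end{proposition}

\begin{proof}
Write $\ell=\ell_{S\boxtimes\bD S'}$, and let $c$ be the right hand side. For an orbit $\CO$, let $\mu_\CO:M\times\CO\to\CO\times\CO$ be the restriction of $\mu$, and let $\iota_\CO:\CO\times\CO\to V\times V$ be the inclusion. The map $\mu_\CO$ is a fibre bundle, with fibre $M_x$ over $(x,x)$.

\smallskip

\noindent{\it Step 1: the open orbit.} Let $\CH^i$ be the $i$-th cohomology sheaf of $\mu_{U*}\bC$. The equivariant local system $\bigoplus_i\CH^i$ corresponds to the representation $H^*(Z)$ of $A_\varphi\times A_\varphi$. This representation is induced from the representation $H^*(Z^0)$ of the diagonal subgroup, so it contains $\rho\boxtimes\overline{\rho'}$ with multiplicity $b(\rho,\rho')$. Now $\iota_{U*}(\CL_\rho\boxtimes\overline{\CL_{\rho'}})[2n]=P_\rho\boxtimes\overline{P_{\rho'}}$, and $[\overline{P_{\rho'}}:\bD S']=d_{\rho'}(S')$ by \eqref{e:conj}. Hence
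\begin{equation}\label{e:c}
\sum_i\ell(\iota_{U*}\CH^i)=c.
\end{equation}
If $h=0$, then $U=V$ is a point and the proof is finished. Assume from now on that $h\ne0$.

\smallskip

\noindent{\it Step 2: the deformation.} Put $M^1=\ker\chi$. Since $d\chi(h)=\kappa(h,h)>0$, we have $M=M^1M^0$. For a connected group, morphisms between equivariant perverse sheaves are automatically equivariant, and so are their subobjects. Consequently the sheaves $S\boxtimes\bD S'$ remain simple and pairwise nonisomorphic as $M^1\times M^1$-equivariant perverse sheaves. We may therefore compute $\ell$ in $D^b_{M^1\times M^1}(V\times V)$.

Let $\CE_N$ be the local system on $\bC^\times$ whose monodromy is a unipotent Jordan block of size $N$. Regard $\chi$ as an $M^1\times M^1$-invariant function on $M\times V$, and set
\[
K^{(N)}=\mu_*\chi^*\CE_N,\qquad K^{(N)}_\CO=\iota_{\CO*}\mu_{\CO*}\chi^*\CE_N.
\]
Since $\CE_N$ is an iterated extension of $N$ trivial local systems,
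\begin{equation}\label{e:N}
\ell(K^{(N)})\le N\,\ell(K).
\end{equation}
Stratify $M\times V$ by the smooth subvarieties $M\times\CO$. On each stratum, the $!$-restriction of the local system $\chi^*\CE_N$ is a shift of its ordinary restriction. So $K^{(N)}$ is an iterated extension of shifts of the complexes $K^{(N)}_\CO$, each occurring once. This gives
\begin{equation}\label{e:strata}
\ell(K_U^{(N)})\le\ell(K^{(N)})+\sum_{\CO\ne U}\ell(K_\CO^{(N)}).
\end{equation}

\smallskip

\noindent{\it Step 3: the other orbits contribute a bounded amount.} Let $\CO=M\cdot x\ne U$. By Lemma \ref{l:invariant}(3), $\chi:M_x\to\bC^\times$ is surjective. Hence $M^1\times M^1$ acts transitively on $\CO\times\CO$, and there are only finitely many irreducible $M^1\times M^1$-equivariant local systems on $\CO\times\CO$. To bound $\ell(K^{(N)}_\CO)$, it therefore suffices to bound the total rank of the cohomology sheaves of $\mu_{\CO*}\chi^*\CE_N$. That rank is $\dim H^*(M_x,\chi^*\CE_N)$.

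Apply the Leray spectral sequence of the fibre bundle $\chi:M_x\to\bC^\times$. Its terms are $H^i(\bC^\times,\mathcal R\otimes\CE_N)$, $i=0,1$, where $\mathcal R$ runs over finitely many local systems independent of $N$. For given $\mathcal R$, these two groups have the same dimension, namely $\dim\Hom(\CE_N^\vee,\mathcal R)$. This is at most the rank of $\mathcal R$, because the monodromy representation of $\CE_N^\vee$ is cyclic. So the last sum in \eqref{e:strata} is bounded by a constant $C$ independent of $N$.

\smallskip

\noindent{\it Step 4: the open orbit contributes $Nc$.} Define $\epsilon:U\times U\to\bC^\times$ by $\epsilon(x',x)=\delta(x')/\delta(x)$. On $M\times U$ we have $\chi=\epsilon\circ\mu_U$. By the projection formula, the cohomology sheaves of $\mu_{U*}\chi^*\CE_N$ are the local systems $\CH^i\otimes\epsilon^*\CE_N$. The open embedding $\iota_U$ is affine, so $\iota_{U*}$ is exact for the perverse $t$-structure. Thus the perverse cohomology sheaves of $K^{(N)}_U$ are the sheaves $\iota_{U*}(\CH^i\otimes\epsilon^*\CE_N)[2n]$. Each is an iterated extension of $N$ copies of $\iota_{U*}\CH^i[2n]$. By \eqref{e:c}, $\ell(K_U^{(N)})=Nc$.

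\smallskip

Now \eqref{e:N} and \eqref{e:strata} give $Nc\le N\ell(K)+C$ for all $N$. Hence $c\le\ell(K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We begin with (2). Let $I_\omega$ be the set of $\rho$ such that $\tau_\rho$ has support $\omega$. Multiply the inequality of Theorem \ref{t:ext} by $m_\psi(S)m_{\psi'}(S')$ and sum over $S,S'\in\Sigma_\omega$. By \eqref{e:support} and Theorem \ref{t:one}, applied to both $\psi$ and $\psi'$, we get
\[
\ext(\Pi_\psi^\omega,\Pi_{\psi'}^\omega)\ge\sum_{\rho,\rho'\in I_\omega}(\dim\rho)\,b(\rho,\rho')\,(\dim\rho').
\]
Fix $\rho'\in I_\omega$. By Lemma \ref{l:blocks}(1) and Theorem \ref{t:input}(3), every constituent of $\rho'\otimes H^*(Z^0)$ lies in $I_\omega$. Since $\dim H^*(Z^0)=2^r$, it follows that
\[
\sum_{\rho\in I_\omega}(\dim\rho)\,b(\rho,\rho')=2^r\dim\rho'.
\]
This proves \eqref{e:main}.

For (1), suppose first that $\psi^\Delta$ and $\psi'^\Delta$ are conjugate. We may assume that they are equal. Then apply (2) to the support of $\tau_1$, which is a representation of $\CG(F)$. If they are not conjugate, the two packets have different infinitesimal characters. They then have no supercuspidal support in common, and all Ext-groups between them vanish.
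\end{proof}

\begin{corollary}\label{c:map}
Let $\psi^\Delta=\psi'^\Delta=\varphi$, and let $\rho,\rho'$ be one-dimensional characters of $A_\varphi$. There is a unique member $\pi_\psi(\rho)=\pi(S)$ of $\CA(\psi)$ with $d_\rho(S)\ne0$. It has the supercuspidal support of $\tau_\rho$, and $m_\psi(S)=d_\rho(S)=1$. Moreover,
\[
\ext(\pi_\psi(\rho),\pi_{\psi'}(\rho'))\ge b(\rho,\rho').
\]
In particular, $\ext(\pi_\psi(\rho),\pi_{\psi'}(\rho))\neq0$.
\end{corollary}

\begin{proof}
The sum in Theorem \ref{t:one} consists of nonnegative integers and equals $1$. The rest follows from \eqref{e:support} and Theorem \ref{t:ext}.
\end{proof}

\section{Explicit results}\label{s:explicit}

\subsection{Odd orthogonal groups}
Let $\CG=SO(2k+1)$. Then $Z=\prod_iO(a_i)\times Z'$, where the $a_i$ are the multiplicities of the irreducible symplectic summands of $\varphi$, and $Z'$ is connected. Let $t$ be the number of $i$ with $a_i$ even. The group $O(a)$ acts trivially on $H^*(SO(a))$ if $a$ is odd. If $a$ is even, it acts by the determinant on one primitive generator and trivially on the others. Hence $b(\rho,\rho')=2^{r-t}$ if $\rho$ and $\rho'$ agree on all factors with $a_i$ odd, and $b(\rho,\rho')=0$ otherwise. In the first case,
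\[
\ext(\pi_\psi(\rho),\pi_{\psi'}(\rho'))\ge2^{r-t}
\]
for any two Arthur parameters with diagonal restriction $\varphi$.

\subsection{Abelian nilradicals, simply laced types}
Let $\CG$ be adjoint and let $\varphi$ be trivial on $W_F$. Assume that $\fj=\fj(-2)\oplus\fj(0)\oplus\fj(2)$, so that $V$ is an abelian nilradical. The orbits form a chain $\CO_0,\CO_1,\dots$, and each $\CO_i$ is the orbit of an Arthur parameter $\psi_i$ \cite[Proposition 3.2]{Ci}. As in \cite{Ci}, write $(i)$ for the intersection complex of $\CO_i$ with trivial local system.

In the cases of Table \ref{ta:bounds}, the sheaves $(i)$ make up one block of the category of equivariant perverse sheaves, and their characteristic cycles are irreducible; see \cite{LW} and \cite[\S5]{Ci}. So $\pi_{\psi_i}(1)=\pi((i))$. The group $Z$ acts on $Z^0$ by inner automorphisms, whence $b(1,1)=2^r$. The last column of the table is therefore a lower bound for $\ext(\pi((i)),\pi((i')))$, for all $i$ and $i'$.

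\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
Type of $G$&Node&Orbits&Type of $Z^0$&Bound\\
\hline
$A_{2k-1}$&$k$&$k+1$&$A_{k-1}$&$2^{k-1}$\\
$D_{2k}$&$2k-1$, $2k$&$k+1$&$C_k$&$2^k$\\
$D_k$&$1$&$3$&$B_{k-2}$&$2^{k-2}$\\
$E_7$&$7$&$4$&$F_4$&$16$\\
\hline
\end{tabular}
\caption{Lower bounds for abelian nilradicals}\label{ta:bounds}
\end{table}

\subsection{Abelian nilradical, type $C$}
Here $G=Sp(2k,\bC)$, $V=S^2\bC^k$ and $Z=O(k)$. The orbit $\CO_i$ consists of the symmetric matrices of rank $i$. Let $(i)'$ be its intersection complex with the sign local system, and put $(0)'=(0)$. By \cite[Theorem 5.9]{LW}, the blocks of the category of perverse sheaves which contain $P_1$ and $P_\sgn$ have as simple objects, respectively,
\[
(k),\ (k-1),\ (k-3),\ \dots\qquad\text{and}\qquad(k)',\ (k-2)',\ (k-4)',\ \dots
\]
Using the characteristic cycles in \cite[Theorem 5.2]{Ci}, we find for $i<k$:
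\[
\big(\pi_{\psi_i}(1),\ \pi_{\psi_i}(\sgn)\big)=
\begin{cases}
\big(\pi((i)),\ \pi((i+1)')\big),&k-i\text{ odd},\\
\big(\pi((i+1)),\ \pi((i)')\big),&k-i\text{ even}.
\end{cases}
\]
If $k$ is odd, then $\ext\ge2^{(k-1)/2}$ for any two representations from the same list. If $k$ is even, then $\ext\ge2^{k/2-1}$ for any two representations from the union of the lists.

\subsection{Supports without tempered representations}
An Arthur packet can involve a supercuspidal support $\omega$ which does not occur in the L-packet of $\psi^\Delta$. For example, take $\CG=PGL(4)$, and let $\psi$ be trivial on $W_F$ and equal to $\bC^2\boxtimes\bC^2$ on $SL(2,\bC)\times SL(2,\bC)$. Then $\CA(\psi)$ contains a representation of the quaternionic inner form. On the other hand $A_\varphi$ is trivial, so the tempered packet lives on the split form. For such $\omega$ the right hand side of \eqref{e:main} is zero. We do not know whether $\ext(\Pi_\psi^\omega,\Pi_{\psi'}^\omega)\ne0$ whenever both of these modules are nonzero.

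\end{document}
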